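\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem}
\usepackage[margin=3cm]{geometry}
\setenumerate{label={\normalfont(\roman*)},itemsep=0pt}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\Sp}{\mathbb S}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\p}{\partial}
\newcommand{\Wl}{W^{1,2}_{\mathrm{loc}}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{\textbf{New minimizing tangent maps into the two-sphere\\ and into complex projective space}}
\author{Claude}
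\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that minimizing tangent maps $\R^d\to\CP^n$ come in continuous families when $d\geq6$ and $n\geq2$, and when $d\geq8$ and $n=1$. Locally, every complex hypersurface is the singular set of a minimizer from a flat domain into $\CP^2$. We also prove a sharp Hardy inequality which holds for all minimizers into $\Sp^2$, in every dimension.
\end{abstract}

\section{Introduction}

This paper concerns the singularities of maps from a domain $\Omega\subset\R^d$ into a compact manifold $N$ which minimize the Dirichlet energy. Blowing up such a map at a singular point produces a \textit{minimizing tangent map}, that is, a nonconstant $0$-homogeneous minimizer $\R^d\to N$. We call two tangent maps \textit{equivalent} if they differ by isometries of the domain and of the target. A basic problem of the regularity theory is to list the equivalence classes and to find out which singular sets they allow.

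When $N=\CP^n$, which includes the round sphere $\Sp^2=\CP^1$, the list is known in two cases:
\begin{enumerate}
\item if $d=3$, it consists of the map $x/|x|$ onto a projective line. This is due to Brezis, Coron and Lieb \cite{BCL} for $n=1$, and to Gianocca, Guerra and Ziener \cite{GGZ} in general;
\item if $d=4$ and the singularity is isolated, it consists of the cone over the Hopf map onto a projective line \cite{GGZ}. For $n=1$ this cone was shown to be minimizing by Coron and Gulliver \cite{CG}.
\end{enumerate}
It is suggested in \cite{GGZ} that minimizing tangent maps may be scarce, at least in low dimensions. Indeed, for $N=\Sp^2$, the only examples we know of in the literature, in any dimension, are the two maps above and their cylindrical extensions. All of them are singular along a linear subspace.

We show that this rigidity ends a few dimensions higher. For the first result we regard $\Sp^2$ as the unit sphere of the imaginary quaternions $\Im\HH$.

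\begin{theorem}\label{thm:S2}
The following are minimizing tangent maps into $\Sp^2$.
\begin{enumerate}
\item On $\R^7=\HH\times\Im\HH$, the map
\[
u(q,x)=\frac{q\,x\,\bar q}{|q|^2|x|}.
\]
Its singular set is the union of a $4$-plane and a complementary $3$-plane.
\item On $\R^{4k}=\HH^k$, for $1=t_1\geq t_2\geq\dots\geq t_k\geq0$, the maps
\[
u_t=\frac{\Phi_t}{|\Phi_t|},\qquad \Phi_t(q)=\sum_{l=1}^k t_l\,q_l\,i\,\bar q_l.
\]
They are pairwise inequivalent. If $k=2$ and $t_2>0$, the singular set is a cone over $\Sp^1\times\Sp^3$.
\end{enumerate}
\end{theorem}

For larger targets, continuous families appear in dimension six, even among isolated singularities.

\begin{theorem}\label{thm:linear}
Let $2\leq m\leq n+1$ and let $a_1,\dots,a_m>0$ satisfy $2\max_l a_l\leq\sum_l a_l$. Then
\[
u_a\colon\C^m\to\CP^n,\qquad u_a(z)=[\sqrt{a_1}\,z_1:\dots:\sqrt{a_m}\,z_m:0:\dots:0],
\]
is a minimizing tangent map. If $u_a$ and $u_b$ are equivalent, then $a$ and $b$ are proportional up to a permutation.
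\end{theorem}

For $m=2$ the hypothesis leaves only the Hopf cone. For $m=3$ it leaves one parameter point for each similarity class of triangles. Adding variables on which the maps do not depend, we conclude that there are uncountably many minimizing tangent maps $\R^d\to\CP^n$ whenever $d\geq6$ and $n\geq2$, or $d\geq8$ and $n=1$.

We next turn to singular sets. Those of minimizers are $(d-3)$-rectifiable \cite{NV}, and for $N=\Sp^2$ much more is known about their top-dimensional part \cite{HL90,HS}. Theorem \ref{thm:S2} shows that for $N=\Sp^2$ they need not be topological manifolds. For $N=\CP^2$ they can be as complicated as complex hypersurfaces.

\begin{theorem}\label{thm:sing}
\begin{enumerate}
\item Let $U\subset\C^k$ be open and let $f$ be holomorphic on $U$, with $\sum_l|\p f/\p w_l|^2\leq2$. Then
\[
u\colon\C^2\times U\to\CP^2,\qquad u(z_0,z_1,w)=[z_0:z_1:f(w)],
\]
is minimizing, and its singular set is $\{0\}\times f^{-1}(0)$.
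\item Let $X\subset\C^k$ be the cone over a projective algebraic set. For suitable $m$ and $n$ there is a minimizing tangent map $\C^m\times\C^k\to\CP^n$ with singular set $\{0\}\times X$.
\end{enumerate}
\end{theorem}

Locally, the bound in (i) is achieved by multiplying $f$ by a constant. Theorem \ref{thm:sing} is thus a counterpart of Federer's theorem that complex varieties minimize area \cite{Fed}. Note that the domain is flat and the target has its standard metric. By contrast, the prescribed singular sets of \cite{JLY} belong to stationary maps into a metric constructed for the purpose.

Holomorphic maps are not minimizing in general, because competitors may have singularities of codimension three. Our last theorem identifies the quantity which decides minimality, up to a universal factor. Set
\[
\Lambda(u):=\sup\left\{\int_\Omega|du|^2\psi^2:\ \psi\in C_c^\infty(\Omega),\ \int_\Omega|d\psi|^2\leq1\right\}.
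\]

\begin{theorem}\label{thm:Hardy}
Let $\Omega\subset\R^d$ be open and let $u\in\Wl(\Omega;\CP^n)$ be weakly harmonic.
\begin{enumerate}
\item If $\Lambda(u)\leq1$, then $u$ is minimizing.
\item If $u$ is minimizing, then $\Lambda(u)\leq2\pi^3$.
\item If $u$ is minimizing and $n=1$, then $\Lambda(u)\leq8$.
\end{enumerate}
The constants $1$ and $8$ are optimal.
\end{theorem}

Part (i) is a standard argument, in the spirit of \cite{JK}. The main point is (iii). For maps into $\Sp^k$ with $k\geq3$, stability alone gives $\Lambda(u)\leq k/(k-2)$. This inequality of Schoen and Uhlenbeck \cite{SU} underlies the regularity theory for spheres, see \cite{Li}, and it degenerates at $k=2$. Part (iii) replaces it, and is a sharp form of the universal energy bound of Hardt, Kinderlehrer and Lin \cite{HKL}. It has the following consequence.

\begin{corollary}\label{cor:density}
Every minimizing tangent map $u\colon\R^d\to\Sp^2$, $d\geq3$, satisfies
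\[
\fint_{\Sp^{d-1}}|du|^2\leq2(d-2)^2.
\]
Equality holds only for $x/|x|$ in $\R^3$ and for the Hopf cone in $\R^4$, up to equivalence. If $4$ divides $d$, there is a minimizing tangent map for which the left-hand side is $d(d-2)$.
\end{corollary}

\begin{remark}[Further examples]
By Theorem \ref{thm:sing}, the map $[z_0:z_1:w^2]$ is minimizing near $0\in\R^6$. It has an isolated singularity whose tangent map is cylindrical; compare \cite{Sz} for minimal hypersurfaces. By Lemma \ref{lem:slice}, the smooth map $[z_0:z_1:1]$ is minimizing on all of $\R^4$. By Proposition \ref{prop:calculus}, normalizing $q_1i\bar q_1+q_2x\bar q_2$ gives a single minimizer $\R^{11}\to\Sp^2$ with uncountably many inequivalent tangent maps, namely those at the points $(0,0,ti)$, $0<t\leq1$.
\end{remark}

\medskip

We now describe the proofs. Theorems \ref{thm:S2}, \ref{thm:linear} and \ref{thm:sing}(i) rest on slicing, which was used for such problems in \cite{CG}. On the slices we use a quaternionic form of Lin's null Lagrangian \cite{Lin}. For Theorem \ref{thm:S2} we work with polynomials $\Phi$ such that the normalization of \textit{every} translate $\Phi+b$ is minimizing. This stronger property, unlike minimality itself, is preserved by sums and by quaternionic conjugation. The polynomials $\Phi_t$ are hyperk\"ahler moment maps and were already known to be harmonic morphisms, cf.\ \cite{BLP}.

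For Theorems \ref{thm:linear} and \ref{thm:sing}(i) we reduce to the target $\Sp^2$ by averaging over projections onto quaternionic lines. This idea is taken from the proof of \cite[Theorem 1.3]{GGZ}. The new step is to pull the null Lagrangian back by a holomorphic map. This calibrates a degenerate weighted energy, and several such energies add up to the Dirichlet energy.

For Theorem \ref{thm:Hardy}(iii) we use the projections of \cite{HKL,HL87} as competitors, and average them against a scale-covariant measure for which the error term integrates to zero.

\begin{remark}[The remaining dimensions]
Our results fall short of locating the exact threshold. We do not know whether new tangent maps exist for $d=5$, or for $d=6$ and $n=1$. Nor do we treat the question in \cite{GGZ} about non-isolated singularities for $d=4$.
\end{remark}

\section{Preliminary results on minimizing maps}

\subsection{Notation and definitions}

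Given $u\in\Wl(\Omega;N)$ and a compact $K\subset\Omega$, a \textit{competitor in $K$} is a map $v\in\Wl(\Omega;N)$ with $v=u$ a.e.\ outside $K$. The map $u$ is \textit{minimizing} if $\int_K|du|^2\leq\int_K|dv|^2$ for all such $K$ and $v$. We write $d_y$ for the differential in a group of variables $y$. If the other variables are frozen at a generic value, then $u$ and $v$ restrict to $\Wl$ maps, and the restriction of $v$ is a competitor for that of $u$. Inequalities on such slices can therefore be integrated by Fubini's theorem.

As in \cite{GGZ}, $\CP^n$ has holomorphic sectional curvature $1$. The differential of $z\mapsto[z]$ sends $X$ to a vector of squared length
\begin{equation}\label{eq:FS}
4|X^\perp|^2/|z|^2,
\end{equation}
where $X^\perp$ is the component of $X$ orthogonal to the complex line through $z$. Hence, if $F$ is holomorphic and $|\p F|^2:=\sum_l|\p F/\p z_l|^2$, then away from the zeros of $F$
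\begin{equation}\label{eq:holo}
|d[F]|^2=2\Delta\log|F|^2\leq8\,|\p F|^2/|F|^2.
\end{equation}

We let $\C$ act on $\HH^m$ on the right, so that $\HH=\C\oplus j\C$, and we set
\[
\mu(q):=qi\bar q,\qquad h(q):=\mu(q)/|q|^2.
\]
The map $h$ is the Hopf cone. It identifies $\CP^1$ isometrically with $\Sp^2\subset\Im\HH$. For $p\neq0$ we have $h(pq)=R_ph(q)$, where $R_p$ is the rotation $y\mapsto py\bar p/|p|^2$.

\subsection{An averaging lemma}

For $a,z\in\HH^m$ write $a\cdot z:=\sum_l\bar a_lz_l$. Let $\pi_a([z]):=h(a\cdot z)$, which maps almost all of $\CP^{2m-1}$ to $\Sp^2$. Let $\gamma$ be the standard Gaussian measure on $\HH^m$. The next lemma is a limiting form of the averaging identity in \cite[\S6.3]{GGZ}.

\begin{lemma}\label{lem:avg}
Let $v\in\Wl(\Omega;\CP^{2m-1})$. For a.e.\ $a$ we have $\pi_a\circ v\in\Wl(\Omega;\Sp^2)$, and for each coordinate direction $\alpha$,
\[
\int|\p_\alpha(\pi_a\circ v)|^2\,d\gamma(a)=|\p_\alpha v|^2\qquad\text{a.e.\ in }\Omega.
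\]
\end{lemma}

\begin{proof}
Let $|z|=1$ and let $X$ be orthogonal to $z\C$. Write $X=zj\lambda+X'$ with $\lambda\in\C$ and $z\cdot X'=0$. By $\mathrm{Sp}(m)$-invariance of $\gamma$, the quaternions $p=a\cdot z$ and $p'=a\cdot X'$ are independent, $p$ is a standard Gaussian, and $p'$ is $|X'|$ times a standard Gaussian. We have $a\cdot X=pj\lambda+p'$, and $pj\lambda$ is orthogonal to $p\C$. Since $|p|^{-2}$ has mean $1/2$, formula \eqref{eq:FS} gives
\[
\int|d\pi_a(X)|^2\,d\gamma=4\int\left(|\lambda|^2+\frac{2|X'|^2}{|p|^2}\right)d\gamma=4|X|^2.
\]
This is the squared length of the corresponding tangent vector to $\CP^{2m-1}$.

It remains to justify the chain rule. The smooth maps $[z]\mapsto\mu(a\cdot z)/(|a\cdot z|^2+\varepsilon|z|^2)$ have differential at most $C|a|/|a\cdot z|$ when $|z|=1$. The square of this bound has a finite $\gamma$-integral, independent of $z$. By Fubini's theorem, for a.e.\ $a$ we have $a\cdot v\neq0$ a.e.\ and $|dv|/|a\cdot v|\in L^2_{\mathrm{loc}}$. We conclude by dominated convergence as $\varepsilon\to0$.
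\end{proof}

\section{Hardy inequalities for harmonic maps into $\CP^n$}

In this section we prove Theorem \ref{thm:Hardy}, beginning with its sharp part.

\subsection{The case of $\Sp^2$}

\begin{proof}[Proof of Theorem \ref{thm:Hardy}(iii)]
Let $\psi\in C^\infty_c(\Omega)$ have support $K$, put $f=\psi^2$, and define
\[
v_b:=\frac{u+fb}{|u+fb|},\qquad b\in\R^3.
\]

\textbf{Step 1: Admissibility.} For $|p|=1$ and $\lambda\geq0$ we have $\int_{|b|<R}|p+\lambda b|^{-2}db\leq CR^3$. Indeed, the integrand is at most $4$ if $\lambda R\leq1/2$, and otherwise the integral is at most $CR/\lambda^2$. So for a.e.\ $b$ we have $u+fb\neq0$ a.e.\ and $|d(u+fb)|/|u+fb|\in L^2(K)$. Approximating $y/|y|$ by $y/\sqrt{|y|^2+\varepsilon}$ shows that $v_b$ is a competitor in $K$ and that the chain rule holds.

\textbf{Step 2: Averaging over directions.} For $|p|=1$, let $\theta$ be the angle between $p$ and $p+\zeta$. For $t\neq1$ set
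\[
\alpha(t):=\fint_{|\zeta|=t}\frac{\sin^2\theta}{|p+\zeta|^2},\qquad
\beta(t):=\fint_{|\zeta|=t}\frac1{|p+\zeta|^2}=\frac1{2t}\log\left|\frac{1+t}{1-t}\right|.
\]
Where $f=0$ we have $dv_b=du$ a.e. Where $f>0$, take $p=u$ and $\zeta=fb$, and let $\p$ be any partial derivative. Since $u+\zeta$ is parallel to $v_b$, the vector $|u+\zeta|\,\p v_b$ is the component of $\p u-(\p f/f)u$ orthogonal to $v_b$. Therefore
\[
|u+\zeta|^2|\p v_b|^2=|\p u|^2-\langle\p u,v_b\rangle^2+2\frac{\p f}{f}\cos\theta\,\langle\p u,v_b\rangle+\frac{(\p f)^2}{f^2}\sin^2\theta.
\]
When $\zeta$ is rotated about $u$, the mean of $\langle\p u,v_b\rangle$ is $0$ and the mean of its square is $\frac12\sin^2\theta\,|\p u|^2$. Averaging the minimality inequality over $|b|=s$, we obtain for a.e.\ $s>0$
\begin{equation}\label{eq:nonlinear}
0\leq\int_{\{f>0\}}\left(\beta(sf)-1-\frac{\alpha(sf)}2\right)|du|^2+\alpha(sf)\frac{|df|^2}{f^2}.
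\end{equation}

\textbf{Step 3: Averaging over scales.} Both $\alpha$ and $\beta-1$ are $O(t^2)$ at $0$, and $0<\alpha\leq\beta$. Hence both are integrable against $t^{-2}dt$, and $\kappa:=\int_0^\infty\alpha\,t^{-2}dt$ is positive. Moreover,
\[
\frac{1-\beta(t)}{t^2}=\frac d{dt}\left(\frac{1-t^2}{4t^2}\log\left|\frac{1+t}{1-t}\right|-\frac1{2t}\right).
\]
The function in parentheses is continuous on $(0,\infty)$ and tends to zero at both ends, so
\[
\int_0^\infty(\beta-1)\,t^{-2}dt=0.
\]
Multiply \eqref{eq:nonlinear} by $s^{-2}$ and integrate in $s$. Fubini's theorem applies, because $f|du|^2$ and $|df|^2/f=4|d\psi|^2$ are integrable. We get
\[
0\leq\kappa\int_{\{f>0\}}\left(-\frac12f|du|^2+\frac{|df|^2}f\right).
\]
Thus $\int|du|^2\psi^2\leq8\int|d\psi|^2$.

The minimizer $x/|x|$ on $\R^3$ has $|du|^2=2/|x|^2$. By the sharp Hardy inequality it has $\Lambda=8$, so the constant is optimal.
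\end{proof}

\subsection{The case of $\CP^n$}

\begin{proof}[Proof of Theorem \ref{thm:Hardy}(i)]
Represent $u$ and a competitor $v$ by rank-one orthogonal projections $P$ and $Q$, and put $P^\perp=1-P$. With the Hilbert--Schmidt norm, $|du|^2=2|dP|^2$. The harmonic map equation reads
\[
\Delta P=2(P^\perp-P)S,\qquad S:=\sum_\alpha(\p_\alpha P)^2.
\]
Here $S\geq0$ commutes with $P$, and $\tr(PS)=\tr(P^\perp S)=\frac14|du|^2$. Let $W=Q-P$, so that $\tr(P^\perp Q)=\frac12|W|^2$. Then
\[
\tr(W\Delta P)=2\tr(P^\perp SQ)+2\tr(PS)\tr(P^\perp Q)\leq\tfrac12|du|^2|W|^2.
\]
Testing the equation with $W$ gives
\[
\int_K|dQ|^2-|dP|^2\geq\int_K|dW|^2-|du|^2|W|^2.
\]
If $\Lambda(u)\leq1$, the right-hand side is nonnegative, by approximating the entries of $W$ with smooth functions.

For optimality, take $u=(\cos x_1,\sin x_1,0)$ on a ball. Its second variation in the direction $(0,0,\psi)$ is $\int|d\psi|^2-|du|^2\psi^2$. So $u$ is unstable as soon as $\Lambda(u)>1$.
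\end{proof}

For (ii) we use the dilations $F^a_t([z])=[P_az+tP_a^\perp z]$, where $0<t\leq1$ and $P_a$ is the projection onto the line $a\in\CP^n$. By \cite[Lemma 3.2]{GGZ}, for $X\in T_p\CP^n$,
\begin{equation}\label{eq:GGZ}
\fint_{\CP^n}|dF^a_t(X)|^2\,da=|X|^2,\qquad\fint_{\CP^n}|\p_tF^a_t(p)|^2\,da=4A_n(t),
\end{equation}
where, after the substitution $s=\tau/(1-\tau)$ in the formula given there,
\[
A_n(t)=\int_0^\infty\frac{s}{(s+t^2)^2}\,d\nu(s),\qquad d\nu=n(1+s)^{-n-1}ds.
\]
The mean of $\langle dF_t^a(X),\p_tF^a_t(p)\rangle$ vanishes, since it is linear in $X$ and invariant under the stabilizer of $p$.

\begin{proof}[Proof of Theorem \ref{thm:Hardy}(ii)]
Let $\sigma(t)=2\int_t^1\sqrt{A_n}$ and $L=\sigma(0)$. We first bound $L$. Put $M_\pm=\int s^{\pm1/2}d\nu$. Then $\int_0^\infty A_n\,dt=\frac\pi4M_-$ and $\int_0^\infty t^2A_n\,dt=\frac\pi4M_+$. The Cauchy--Schwarz inequality with weight $t^2+M_+/M_-$ yields $L^2\leq\pi^2\sqrt{M_+M_-}$. Furthermore,
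\[
M_+M_-=\frac\pi2\,\frac{\Gamma(n-\frac12)\Gamma(n+\frac12)}{\Gamma(n)^2}\leq\frac{\pi^2}4,
\]
because the middle expression decreases in $n$. Hence $L^2\leq\pi^3/2$.

Fix $\psi\in C_c^\infty(\Omega)$ and $c>0$, and let $g=\min(\psi^2/c,1)$. For $0<\rho<1$ the function $t_\rho=\sigma^{-1}(\rho Lg)$ is Lipschitz and bounded away from $0$. So $v^a_\rho=F^a_{t_\rho}(u)$ is a competitor, and by \eqref{eq:GGZ}
\[
\fint|dv^a_\rho|^2\,da=|du|^2+\rho^2L^2|dg|^2.
\]
For a.e.\ $a$, the line $u(x)$ is not orthogonal to $a$ for a.e.\ $x$. For such $a$, the maps $v^a_\rho$ converge a.e.\ as $\rho\to1$ to a map $v^a$, which equals $a$ on $\{\psi^2\geq c\}$. By Fatou's lemma and weak compactness, $v^a$ is a competitor for a.e.\ $a$. Its differential vanishes a.e.\ on $\{\psi^2\geq c\}$. On the open set $\{\psi^2<c\}$, the last identity holds for $v^a$ with $\rho=1$. Minimality therefore gives
\[
\int_{\{\psi^2\geq c\}}|du|^2\leq\frac{4L^2}{c^2}\int_{\{\psi^2<c\}}\psi^2|d\psi|^2.
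\]
Integrating over $c>0$, as in Maz'ya's capacitary method, we find $\Lambda(u)\leq4L^2\leq2\pi^3$.
\end{proof}

\section{Tangent maps $\R^d\to\Sp^2$}

\subsection{A null Lagrangian}

Write $(e_1,e_2,e_3)=(i,j,k)$ and orient $\HH$ by $(1,i,j,k)$. The constant two-forms $\omega_l(X,Y):=\langle e_lX,Y\rangle$ are self-dual. For a map $v=\sum v_le_l$ from an open subset of $\HH$ into $\Sp^2$, set
\[
\mathcal N(v):=\langle e_1\nabla v_2,\nabla v_3\rangle+\langle e_2\nabla v_3,\nabla v_1\rangle+\langle e_3\nabla v_1,\nabla v_2\rangle.
\]
By self-duality,
\begin{equation}\label{eq:form}
\mathcal N(v)\,\mathrm{vol}=\omega_1\wedge dv_2\wedge dv_3+\omega_2\wedge dv_3\wedge dv_1+\omega_3\wedge dv_1\wedge dv_2.
\end{equation}
If $\omega$ is any smooth closed two-form and $v$ is a competitor for $u$ in $K$, then
\begin{equation}\label{eq:null}
\int_K\omega\wedge dv_r\wedge dv_s=\int_K\omega\wedge du_r\wedge du_s.
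\end{equation}
Indeed, the difference of the integrands is $\omega\wedge\big(d(v_r-u_r)\wedge dv_s+du_r\wedge d(v_s-u_s)\big)$, and each term integrates to zero by Stokes' theorem and approximation.

\begin{lemma}\label{lem:calib}
We have $2\mathcal N(v)\leq|dv|^2$ a.e., with equality for $v=(\mu+b)/|\mu+b|$, for every $b\in\Im\HH$. In particular, these maps are minimizing.
\end{lemma}

\begin{proof}
The expression $\mathcal N$ is unchanged if $(e_1,e_2,e_3)$ is replaced by another oriented orthonormal basis $(y,y',y'')$ of $\Im\HH$. At a given point choose $y=v$, and let $v',v''$ be the components of $v$ along $y',y''$. The gradient of the component along $y$ vanishes there. Hence
\[
2\mathcal N(v)=2\langle y\nabla v',\nabla v''\rangle\leq|\nabla v'|^2+|\nabla v''|^2=|dv|^2,
\]
with equality if and only if $\nabla v''=y\nabla v'$.

For every $e\in\Im\HH$ we have $\nabla\langle e,\mu\rangle=-2eqi$. So for $v=(\mu+b)/|\mu+b|$,
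\[
\nabla v'=-\frac{2y'qi}{|\mu+b|},\qquad\nabla v''=-\frac{2y''qi}{|\mu+b|},
\]
and equality holds because $y''=yy'$. The zero set of $\mu+b$ is the origin if $b=0$, and otherwise a circle along which $\mu$ is a submersion. In both cases $v\in\Wl$. Minimality follows from \eqref{eq:form} and \eqref{eq:null}.
\end{proof}

\subsection{Admissible polynomials}

\begin{definition}
A polynomial map $\Phi\colon\R^d\to\Im\HH$ is \textit{admissible} if $(\Phi+b)/|\Phi+b|$ is minimizing on $\R^d$ for every $b\in\Im\HH$ such that $\Phi+b\not\equiv0$.
\end{definition}

Constants are admissible. So is the identity of $\Im\HH$, by \cite{BCL,Lin}, and so is $\mu$, by Lemma \ref{lem:calib}. Admissibility is preserved by isometries of the domain, by rotations of the target and by multiplication with real constants. Every $c\in\Im\HH$ has the form $|c|\mu(p)$ with $|p|=1$. Hence $q\mapsto qc\bar q=|c|\mu(qp)$ is admissible.

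\begin{proposition}\label{prop:calculus}
If $\Phi(x)$ and $\Psi(y)$ are admissible, then so are
\[
(x,y)\mapsto\Phi(x)+\Psi(y)\qquad\text{and}\qquad(q,x)\mapsto q\,\Phi(x)\,\bar q,\quad q\in\HH.
\]
\end{proposition}

\begin{proof}
Both polynomials are admissible in each of their two groups of variables when the other group is frozen. For the sum this holds because constants may be added. For the second polynomial, freezing $q\neq0$ gives $|q|^2R_q\Phi$, and freezing $x$ gives $qc\bar q$.

Let $u$ be the normalization of a translate of either polynomial, assumed not identically zero. Almost every slice of $u$, in either group of variables, is then minimizing. By Theorem \ref{thm:Hardy}(iii), the energies of these slices on a ball of given radius are uniformly bounded. Taking difference quotients, we see that $u\in\Wl$. Now let $v$ be a competitor for $u$. Integrate the minimality inequalities over each of the two families of slices, and add the results. This gives $\int_K|du|^2\leq\int_K|dv|^2$.
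\end{proof}

\subsection{Proof of Theorem \ref{thm:S2} and Corollary \ref{cor:density}}

\begin{proof}[Proof of Theorem \ref{thm:S2}]
The polynomials $qx\bar q$ and $\Phi_t$ are homogeneous, and admissible by Proposition \ref{prop:calculus}. Their normalizations are therefore minimizing tangent maps.

The map in (i) is smooth off $\{q=0\}\cup\{x=0\}$. It is discontinuous at each nonzero point of this set, because a slice through that point is equivalent to $x/|x|$ or to $h$. The singular set is closed, so it also contains the origin.

In (ii), suppose that $u_t$ and $u_s$ are equivalent. Then $A=\Phi_t\circ Q$ and $B=R\Phi_s$ are pointwise parallel, for some orthogonal maps $Q$ and $R$. Thus their components satisfy $A_1B_l=A_lB_1$. The quadratic form $B_1$ has rank at least four, so it is irreducible, and it does not divide $B_2$. It follows that $A=\lambda B$ for a constant $\lambda$. For each unit $e\in\Im\HH$, the quadratic form $\langle e,\Phi_t\rangle$ has eigenvalues $\pm t_l$, each occurring twice. Since $t_1=s_1=1$, we get $t=s$.

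Finally let $k=2$ and $t_2>0$. We have $\mu(qj)=-\mu(q)$, and $\mu(p)=\mu(p')$ exactly when $p\in p'e^{i\R}$. Hence
\[
\Phi_t^{-1}(0)=\big\{(\sqrt{t_2}\,qje^{i\vartheta},\,q):q\in\HH,\ \vartheta\in\R\big\},
\]
which is a cone over $\Sp^1\times\Sp^3$. Away from the origin $\Phi_t$ is a submersion, so $u_t$ is singular at every point of this cone.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:density}]
Apply Theorem \ref{thm:Hardy}(iii) to $\psi=\chi(r)\eta(\omega)$ in polar coordinates. Optimizing in $\chi$ by the sharp Hardy inequality, we obtain
\begin{equation}\label{eq:link}
\int_{\Sp^{d-1}}|du|^2\eta^2\leq\int_{\Sp^{d-1}}8|d\eta|^2+2(d-2)^2\eta^2.
\end{equation}
The choice $\eta=1$ gives the bound.

If equality holds for $\eta=1$, the first variation of \eqref{eq:link} shows that $|du|^2=2(d-2)^2$ a.e.\ on the sphere. The harmonic map equation becomes $-\Delta u=2(d-2)^2u$. So the components of $u$ are spherical harmonics of degree $d-2$. By a theorem of Wood \cite{Wood}, every polynomial map $\Sp^4\to\Sp^3$ is constant. Restricting $u$ to great four-spheres thus rules out $d\geq5$. If $d=3$, then $u|_{\Sp^2}$ is linear, hence an isometry. If $d=4$, then $u|_{\Sp^3}$ is smooth, and $u$ is equivalent to the Hopf cone by \cite[Theorem 1.2]{GGZ}, which is statement (ii) at the start of the introduction.

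For $d=4k$, iterating Proposition \ref{prop:calculus} shows that $u=h(q_k\cdots q_1)$ is minimizing. It has $|du|^2=\sum_l8/|q_l|^2$. The mean of $|q_l|^{-2}$ on $\Sp^{d-1}$ is $(d-2)/2$, so the mean of $|du|^2$ is $d(d-2)$.
\end{proof}

\section{Holomorphic minimizers into $\CP^n$}

\subsection{Four-dimensional slices}

\begin{lemma}\label{lem:slice}
Let $f$ be holomorphic on an open set $D\subset\C$. Let $\xi_0,\xi_1\in\C^{n+1}$ be orthonormal, let $c\in\C^{n+1}$, and suppose that
\[
u(z,w)=[z\xi_0+f(w)\xi_1+c]
\]
belongs to $\Wl(\C\times D;\CP^n)$. Then every competitor $v$ in $K$ satisfies
\begin{equation}\label{eq:weighted}
\int_K|f'|^2|d_zu|^2+|d_wu|^2\leq\int_K|f'|^2|d_zv|^2+|d_wv|^2.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $D$ is connected. We may also assume that $f$ is nonconstant, since otherwise the left-hand side vanishes. Embed $\C^{n+1}$ unitarily in some $\HH^m$ so that $\xi_0=(1,0,\dots,0)$ and $\xi_1=(j,0,\dots,0)$, and set
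\[
G(z,w):=z+jf(w)\in\HH.
\]
If $a_1\neq0$, then $a\cdot(\xi_0z+\xi_1f(w)+c)=\bar a_1(G+b)$ for a constant $b\in\HH$. So $\pi_a\circ u$ is a rotation of $U:=h(G+b)$. By Lemma \ref{lem:avg}, it suffices to prove \eqref{eq:weighted} for $U$ and an $\Sp^2$-valued competitor $V$, whenever $U\in\Wl$.

Off the null set $\{f'=0\}$, the map $G$ is a local diffeomorphism with Jacobian $|f'|^2$, for a suitable orientation of $\C\times D$. It is isometric in $z$ and conformal with factor $|f'|$ in $w$. Apply Lemma \ref{lem:calib} to $V\circ G^{-1}$ and pull back \eqref{eq:form}. Summing over cyclic permutations $(l,r,s)$ of $(1,2,3)$, we obtain
\[
2\sum G^*\omega_l\wedge dV_r\wedge dV_s\leq\big(|f'|^2|d_zV|^2+|d_wV|^2\big)\,\mathrm{vol}\qquad\text{a.e.}
\]
Equality holds for $V=U$, because $U\circ G^{-1}$ is a translate of $h=\mu/|\mu|$. The forms $G^*\omega_l$ are smooth and closed on all of $\C\times D$. By \eqref{eq:null}, the left-hand side has the same integral over $K$ for $U$ and for $V$, and the claim follows.
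\end{proof}

\subsection{Proof of Theorem \ref{thm:linear}}

Since $|du_a|\leq C/|z|$, we have $u_a\in\Wl$. Normalize so that $\sum_la_l=2$. The hypothesis says that $a$ lies in the polytope $\{a\in[0,1]^m:\sum_la_l=2\}$. The vertices of this polytope are the vectors with two entries equal to $1$ and the others equal to $0$. Hence there are numbers $c_{lr}=c_{rl}\geq0$, for $l\neq r$, with $\sum_{r\neq l}c_{lr}=a_l$. For every map $v$,
\begin{equation}\label{eq:split1}
|dv|^2=\sum_{l<r}c_{lr}\left(\frac{|d_{z_l}v|^2}{a_l}+\frac{|d_{z_r}v|^2}{a_r}\right).
\end{equation}
Freeze all variables except $z=\sqrt{a_l}\,z_l$ and $w=\sqrt{a_r}\,z_r$. The restriction of $u_a$ then has the form in Lemma \ref{lem:slice}, with $f(w)=w$. So $u_a$ minimizes the integral of each summand in \eqref{eq:split1}, and it is minimizing.

Let $\rho_a(z)=\sum_la_l|z_l|^2$. If $u_a$ and $u_b$ are equivalent through an orthogonal map $Q$ of the domain, then \eqref{eq:holo} shows that $\log(\rho_a\circ Q/\rho_b)$ is harmonic away from $0$. Being $0$-homogeneous, this function is constant. Thus $\rho_a$ and $\rho_b$ have proportional eigenvalues. \qed

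\subsection{Proof of Theorem \ref{thm:sing}}

\begin{proof}[Proof of (i)]
Write $z=(z_0,z_1)$. By \eqref{eq:holo}, $|du|^2\leq32/|z|^2$, so $u\in\Wl$. The map is smooth off $\{0\}\times f^{-1}(0)$. If $f(w)=0$, then $u(\cdot,w)$ is the Hopf cone, so $u$ is singular at $(0,w)$.

Put $f_l=\p f/\p w_l$. For every map $v$ we have the identity
\begin{equation}\label{eq:split2}
\begin{aligned}
|dv|^2={}&\Big(1-\frac12|\p f|^2\Big)\big(|d_{z_0}v|^2+|d_{z_1}v|^2\big)\\
&+\frac12\sum_{r=0}^1\sum_{l=1}^k\big(|f_l|^2|d_{z_r}v|^2+|d_{w_l}v|^2\big).
\end{aligned}
\end{equation}
The weight in the first line is nonnegative by hypothesis, and it is constant on each slice $\{w=\mathrm{const}\}$. On such a slice, Lemma \ref{lem:slice} applies with the identity function in place of $f$. Hence $u$ minimizes the integral of the first line.

For a summand in the second line, freeze all variables except $z_r$ and $w_l$. Lemma \ref{lem:slice} applies to the function $w_l\mapsto f(w)$, and its weighted energy is exactly that summand. So $u$ minimizes the integral of every term in \eqref{eq:split2}.
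\end{proof}

\begin{proof}[Proof of (ii)]
Write $X$ as the zero set of a vector $f(w)$ of homogeneous polynomials. After multiplying them by monomials, we may assume that they have a common degree $s+1$. After scaling, we may assume that $|\p f|\leq|w|^s$. For $x=(z,w)\in\C^m\times\C^k$ with $m\geq2$, define
\[
G(x):=z\otimes x^{\otimes s},\qquad u(x):=[G(x):f(w)].
\]
The map $u$ is $0$-homogeneous, and it is holomorphic off $\{0\}\times X$. Let $w\in X\setminus\{0\}$. The limit of $u(\varepsilon z,w)$ as $\varepsilon\to0$ depends on $[z]$, so $u$ is singular at $(0,w)$. It is also singular at the origin, being nonconstant. Thus its singular set is $\{0\}\times X$.

We have $|G|^2=|z|^2|x|^{2s}$, and
\[
|\p G|^2=\tfrac14\Delta|G|^2=m|x|^{2s}+s(m+k+s+1)|z|^2|x|^{2s-2}.
\]
By \eqref{eq:holo},
\[
|du|^2\leq\frac{8\big((s+1)m+C\big)}{|z|^2},\qquad C:=s(k+s+1)+1.
\]
In particular $u\in\Wl$. It is weakly harmonic, since it is holomorphic off the subspace $\{z=0\}$, which has zero capacity. Hardy's inequality in $\C^m$ reads
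\[
(m-1)^2\int\frac{\psi^2}{|z|^2}\leq\int|d_z\psi|^2.
\]
Choose $m$ so large that $8((s+1)m+C)\leq(m-1)^2$. Then $\Lambda(u)\leq1$, and $u$ is minimizing by Theorem \ref{thm:Hardy}(i).
\end{proof}

\end{document}
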